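\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\ep}{\epsilon}
\newcommand{\sg}{\sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Bun}{\mathrm{Bun}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\title{Toda $\tau$ functions and blow-up equations\\ for all simple gauge groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
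Bershtein and Shchechkin proved that the Painlev\'e III$_3$ $\tau$ function is a Fourier series of $c=1$ irregular conformal blocks, that is, of $SU(2)$ Nekrasov functions. We prove the corresponding formula for every simple gauge group, as conjectured by Bonelli, Globlek and Tanzini. The Painlev\'e equation is replaced by the non-autonomous Toda system of the Langlands dual affine algebra, and the series converges for all values of the time.

The proof uses blow-up relations, which we deduce from a residue formula for the Nekrasov function. The same argument proves the Nakajima--Yoshioka blow-up equations for every simple group, including the exceptional and non-simply-laced ones.
\end{abstract}

\tableofcontents

\section{Introduction}

The Kyiv formula writes a Painlev\'e $\tau$ function as a Fourier series of conformal blocks with $c=1$. It was conjectured by Gamayun, Iorgov and Lisovyy \cite{GIL}. Bershtein and Shchechkin \cite{BS} proved it for Painlev\'e VI and III$'_3$ by means of bilinear relations; see \cite{ILT,GL,Nek,JN,BFT} for other approaches. By the AGT correspondence, the blocks for Painlev\'e III$'_3$ are the Nekrasov functions of pure $SU(2)$ gauge theory. Bonelli, Globlek and Tanzini \cite{BGT} proposed an extension of this formula to any simple gauge group and checked it in low instanton orders. We prove their conjecture.

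Let $G$ be a simply connected simple complex group of rank $r$, with maximal torus $T$, Cartan algebra $\mathfrak t$, roots $\Delta$ and coroot lattice $Q^\vee$. Denote the simple roots by $\alpha_i$, the fundamental coweights by $\omega_i$, the highest root by $\vartheta=\sum m_i\alpha_i$, the half-sum of positive roots by $\rho$, and the dual Coxeter number by $h^\vee=1+\rho(\vartheta^\vee)$. Normalize the invariant form on $\mathfrak t$ by $(\vartheta^\vee,\vartheta^\vee)=2$ and write $k^2=(k,k)$. Put $c_i=(\alpha_i^\vee,\alpha_i^\vee)/2$ and $c_0=m_0=1$. Let $A_{ij}=\alpha_i(\alpha_j^\vee)$, $0\le i,j\le r$, be the affine Cartan matrix.

The non-autonomous Toda system for $x(t)\in\mathfrak t$ is
\begin{equation}\label{toda}
\ddot x=\nabla V,\qquad V=\sum_{i=1}^r c_ie^{(\alpha_i^\vee,x)}+te^{-(\vartheta^\vee,x)},
\end{equation}
where a dot denotes $t\,d/dt$. Its $\tau$ function is defined by $\dot\tau/\tau=H=\frac12\dot x^2-V$. The functions
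\begin{equation}\label{tauj}
\tau_0=\tau,\qquad \tau_j=t^{\rho(\omega_j)/h^\vee}e^{-(\omega_j,x)}\tau^{m_j}\quad(1\le j\le r)
\end{equation}
satisfy the $\tau$ form of the system,
\begin{equation}\label{tauform}
\tau_j\ddot\tau_j-\dot\tau_j^2=-c_j^2\,t^{1/h^\vee}\prod_{i\ne j}\tau_i^{-A_{ij}},\qquad 0\le j\le r.
\end{equation}
Up to normalization this is the system of \cite{BGT}. For $G=SL_2$ the function $e^{(\alpha_1^\vee,x)}$ solves Painlev\'e III$'_3$, and $\tau$ is the $\tau$ function of \cite{BS}.

Let $Z(a,\ep_1,\ep_2|q)=\sum_{d\geq0}Z_d\,q^d$ be the Nekrasov function of $G$. Thus $Z_d$ is the equivariant volume of the Uhlenbeck space of instantons of charge $d$ (see Subsection \ref{ss:def}). With $\mathsf G$ the Barnes function, put
\[
\mathcal F(\sg|t)=t^{\sg^2/2}Z(\sg,-1,1|t),\qquad C(\sg)=\prod_{\alpha\in\Delta}\frac1{\mathsf G(1+\alpha(\sg))},
\]
and let $\Omega=\{\sg\in\mathfrak t\mid\alpha(\sg)\notin\ZZ\text{ for all }\alpha\in\Delta\}$. Our main result is the following.

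\begin{thm}\label{thm:1}
Let $G$ be any simply connected simple group, $\sg\in\Omega$ and $\eta\in\mathfrak t$. Define
\begin{equation}\label{kyiv}
\tau(t)=\sum_{k\in Q^\vee}s^k\,C(\sg+k)\,\mathcal F(\sg+k|t),\qquad
s^k=e^{(k,\eta)}\prod_{\alpha>0}\left(\frac{\Gamma(\alpha(\sg))}{\Gamma(1-\alpha(\sg))}\right)^{\alpha(k)}.
\end{equation}
\begin{enumerate}
\item[(a)] The double series in $k$ and the instanton number converges absolutely and locally uniformly in $(\sg,\eta,\log t)\in\Omega\times\mathfrak t\times\CC$. In particular, $Z(\sg,-1,1|t)$ is entire in $t$.
\item[(b)] There are entire functions $\tau_1,\dots,\tau_r$ of $\log t$ which, together with $\tau_0=\tau$, satisfy \eqref{tauform}. If $m_j=1$, then $\tau_j$ is the series \eqref{kyiv} summed over $k\in-\omega_j+Q^\vee$.
\item[(c)] If $0<\operatorname{Re}\alpha(\sg)<1$ for all $\alpha>0$, then $\tau$ is the $\tau$ function of a solution of \eqref{toda} with $x(t)=\sg\log t+\eta+o(1)$ as $t\to+0$.
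\end{enumerate}
\end{thm}

The affine Weyl group acts on $(\sg,s)$ and changes $\tau$ only by a constant factor. So (c) covers every $\sg$ for which no $\operatorname{Re}\alpha(\sg)$ is an integer.

For $G=SL_2$ we recover \cite[Theorem 1.1]{BS}, whose convergence was proved in \cite{ItLT}. For $SL_N$ the formula appears in \cite{BGM,GGH}, a related formula for Fuchsian systems is proved in \cite{GaIL}, and convergence is studied in \cite{ABT}. For the other types we know of no earlier proof. There the Fock space of $N$ fermions and the sums over Young diagrams are not available in general, and the system \eqref{tauform} is not bilinear.

Our second result holds for arbitrary $\ep_1,\ep_2$. For a coweight $k$ put
\begin{equation}\label{ell}
\ell_k=\prod_{\alpha\in\Delta}\Biggl(\prod_{\substack{i,j\ge0\\ i+j<-\alpha(k)}}\bigl(\alpha(a)-i\ep_1-j\ep_2\bigr)\prod_{\substack{i,j\ge1\\ i+j\le\alpha(k)}}\bigl(\alpha(a)+i\ep_1+j\ep_2\bigr)\Biggr).
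\end{equation}

\begin{thm}\label{thm:2}
For every simply connected simple group $G$,
\begin{multline*}
\sum_{k\in Q^\vee}\frac{q^{k^2/2}\,e^{u\left((a,k)+(\ep_1+\ep_2)k^2/2\right)}}{\ell_k}\,
Z(a+k\ep_1,\ep_1,\ep_2-\ep_1|qe^{u\ep_1})\,Z(a+k\ep_2,\ep_1-\ep_2,\ep_2|qe^{u\ep_2})\\
=Z(a,\ep_1,\ep_2|q)+O(u^{2h^\vee}).
\end{multline*}
\end{thm}

Nakajima and Yoshioka proved these equations for $SL_N$. For other groups they derived them under assumptions on the Uhlenbeck space of the blow-up \cite[\S9]{NY}, and the equations have since been used to compute instanton sums, see \cite{KKKLS}. Our proof needs no moduli space on the blow-up.

The argument has three parts. First we compute $Z$, and its analogue $\Psi$ with a surface defect, on stacks of stable maps to affine flag schemes. This realizes Braverman's interpretation of these series as $J$-functions \cite{Br}. Givental's localization argument \cite{Giv} then gives their poles and residues. For $SL_N$ the residue formula for $Z$ is due to Sysoeva and Bykov \cite{SB}, and for $SL_2$ it is Zamolodchikov's recursion.

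Next we show that the residue formula is preserved by the blow-up sum. This is the key step. Together with decay in $a$, it gives Theorem \ref{thm:2} and a similar relation between $\Psi$ and $Z$.

Finally we let $\ep_1\to0$ in the latter relation. This way of obtaining the Kyiv formula is due to Nekrasov and Jeong \cite{Nek,JN} for $SL_2$; see also \cite{BFT}. The limit of $\Psi$ for general $G$ was studied in \cite{BE}. To prove convergence we write $\tau$ as a matrix element, following Leznov and Saveliev \cite{LS}.

The three parts occupy Sections \ref{s:geom}, \ref{s:blow} and \ref{s:tau}. Section \ref{s:end} lists some consequences and the cases that are not covered.

\section{Instantons and stable maps}\label{s:geom}

\subsection{Nekrasov function and flag schemes}\label{ss:def}

Integrals are equivariant for $T\times\CC^*\times\CC^*$, with parameters $(a,\ep_1,\ep_2)$. Here $\ep_1,\ep_2$ are the tangent weights at $0$ of two lines $\PP^1_z,\PP^1_w$. Integrals are defined by localization when the fixed locus is compact, and they commute with proper push-forward. In particular, the volume $\int1$ is invariant under proper birational maps.

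Let $\Bun^d$ be the moduli space of $G$-bundles on $\PP^1_z\times\PP^1_w$ with $c_2=d$, trivialized along $z=\infty$ and $w=\infty$. Fix a faithful self-dual representation $U$ of $G$, of Dynkin index $\iota$. Passing to the associated vector bundle maps $\Bun^d$ to the ADHM variety \cite{Nak}
\[
M_0=\{(B_1,B_2,\mathsf i,\mathsf j)\mid[B_1,B_2]+\mathsf{ij}=0\}/\!/GL_{\iota d},\qquad \mathsf i\colon U\to\CC^{\iota d},\quad \mathsf j\colon\CC^{\iota d}\to U.
\]
Let $\mathcal U^d$ be the closure of the image. Up to a finite birational map, this is the Uhlenbeck space of \cite{BFG,BFN}. By definition $Z_d=\int_{\mathcal U^d}1$. This function is invariant under the Weyl group.

For $P=G$ or $P=B$ let $X=X_P=G((w^{-1}))/\mathcal P$ be the Kashiwara flag scheme, with base point $o$. Here $\mathcal P=G[w]$ for $P=G$. For $P=B$ the group $\mathcal P$ consists of the elements of $G[w]$ whose value at $0$ lies in the negative Borel subgroup. We use the following standard facts \cite{Kas,BFG}.

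\begin{enumerate}
\item[(i)] $X$ is separated. It classifies $G$-bundles on $\PP^1_w$ with a trivialization on the formal neighbourhood of $\infty$ and, for $P=B$, a Borel reduction at $0$. The space $\Bun^d$ is the space of maps $(\PP^1_z,\infty)\to(X_G,o)$ of degree $d$.
\item[(ii)] The fixed points of $T\times\CC^*$ form the affine Weyl group orbit of $o$. The corresponding translates of the big cell cover $X$. The big cell is equivariantly isomorphic to $T_oX$. Its weights are the multiples $n\ep_2$, $n\geq1$, and the \emph{real weights}
\[
\beta=\alpha(a)+n\ep_2,\qquad\alpha\in\Delta,\quad n\ge n_\alpha,
\]
each of multiplicity one. Here $n_\alpha=0$ if $P=B$ and $\alpha>0$, and $n_\alpha=1$ otherwise.
\item[(iii)] The degree of a curve in $X_B$ is a nonnegative integral combination $\theta=\gamma+dK=\sum_{i=0}^r\theta_i\alpha_i^\vee$, where $\gamma\in Q^\vee$ and $\alpha_0^\vee=K-\vartheta^\vee$. For $X_G$ only $d$ is retained, and we put $\gamma=0$. In both cases the anticanonical degree is $2|\theta|$, where $|\theta|=\rho(\gamma)+h^\vee d$ is the \emph{height}. The complement of the big cell in $X_G$ is a divisor of degree $d$ on such a curve.
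\end{enumerate}

We write $\bq^\theta=q^de^{(\gamma,x)}$, and we set $x=0$ when $P=G$.

A real weight $\beta$ gives an invariant rational curve joining $o$ to $s_\beta o$. Its degree is $\beta^\vee=\alpha^\vee+\frac n2(\alpha^\vee,\alpha^\vee)K$. There are no other invariant complete irreducible curves through $o$. Indeed, a real weight is not proportional to any other weight of $T_oX$, so any other such curve would lie in $X^T$. But by (ii), $X^T$ is a disjoint union of affine spaces, one around each fixed point, and contains no complete curve.

\subsection{Stable maps}

Let $\N^\theta$ be the stack of genus zero stable maps $f\colon(\Sigma,p)\to(X,o)$ of degree $\theta\neq0$. Let $\overline\M^\theta$ be the stack of stable maps $(\Sigma,p)\to(\PP^1_z\times X,(\infty,o))$ of degree $(1,\theta)$. Let $\M^\theta\subset\overline\M^\theta$ be the open part where $p$ lies on the component which dominates $\PP^1_z$.

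\begin{Lemma}\label{l:stack}
The stacks $\N^\theta$ and $\overline\M^\theta$ are Deligne--Mumford and have equivariant proper maps $R_2$ to the space $\CC^{\iota d}$ of monic polynomials in $w$ of degree $\iota d$. The image of $\N^\theta$ has dimension at most $d$. The stacks $\N^\theta$ and $\M^\theta$ are smooth over the stack of prestable curves, and have dimensions $2|\theta|-2$ and $2|\theta|$.
\end{Lemma}

\begin{proof}
A family of maps gives a $G$-bundle on $\Sigma\times\PP^1_w$, trivialized along $p\times\PP^1_w$ and formally along $w=\infty$. Let $\mathcal E$ be the vector bundle associated with $U$, and let $\mathrm{pr}$ be the projection along $\Sigma$. The complex $R\mathrm{pr}_*\mathcal E(-p)$ is locally given by a square matrix and is acyclic at $w=\infty$. Its determinant defines a monic polynomial $R_2(w)$ of degree $c_2(\mathcal E)=\iota d$.

The polynomial $R_2$ annihilates $R^1\mathrm{pr}_*\mathcal E(-p)$. Hence every section of $\mathcal E|_p$ over $\CC_w$ extends uniquely along $\Sigma$ after multiplication by $R_2$. The same holds for $\mathcal E^*\cong\mathcal E$. Therefore the formal trivialization extends to the complement of $R_2=0$. Moreover, at every point of $\Sigma$ the lattice $L\subset U((w^{-1}))$ of sections over $\CC_w$ satisfies
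\[
R_2\,U[w]\subset L\subset R_2^{-1}U[w].
\]

Consider pairs of a monic polynomial and a point of $X$ which satisfy these inclusions. They form a bounded part $Y$ of the Beilinson--Drinfeld Grassmannian, or a $G/B$-bundle over it if $P=B$. The scheme $Y$ is projective over $\CC^{\iota d}$, and its fibres embed in $X$. So $\N^\theta$ is the closed substack of the Kontsevich stack of $Y/\CC^{\iota d}$ on which $f(p)=o$ and the polynomial of $f$ equals the given one. The same applies to $\overline\M^\theta$. This proves the first assertion.

Let $\mathfrak a$ be the sheaf of infinitesimal automorphisms of the bundle, with its reduction if $P=B$. Since $\mathcal O_\Sigma(-p)$ is acyclic, the formal trivialization is determined by its restrictions to $w=\infty$ and to $p$. So deformations of $f$ with fixed source are governed by the cohomology of $\mathfrak a(-p\times\PP^1_w-\Sigma\times\infty)$. The sheaf $R^1\mathrm{pr}_*$ of this has finite support, hence $H^2=0$. This gives smoothness, and the dimensions follow from (iii).

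In particular, maps with irreducible source are dense. For such a map, exchange the two factors of $\Sigma\times\PP^1_w$. The roots of $R_2$ become the points where a map $\PP^1_w\to X_G$ of degree $d$ leaves the big cell. So $R_2$ has at most $d$ distinct roots, which bounds the dimension of the image.
\end{proof}

We can now define
\[
J^P(a,\ep_1,\ep_2|q)=\sum_\theta J_\theta\,\bq^\theta,\qquad J_\theta=\int_{\M^\theta}1,\qquad\Psi=J^B.
\]

\begin{prop}\label{p:uhl}
We have $J^G=Z$.
\end{prop}

\begin{proof}
The ADHM monad shows that a point of $\Bun^d$ corresponds to the map $z\mapsto\phi(z,\cdot)\,o$, where
\[
\phi(z,w)=1+\mathsf j(w-B_2)^{-1}(z-B_1)^{-1}\mathsf i.
\]
Indeed, $\phi$ is the transition function between the trivializations along the lines $z=\mathrm{const}$ and along the lines $w=\mathrm{const}$. We have $R_2=\det(w-B_2)$. Put $R_1=\det(z-B_1)$ and $R_3=R_1R_2(\phi-1)$. The roots of $R_1$ are the points where the map leaves the big cell. The non-leading coefficients of $R_1,R_2$ and the coefficients of $R_3$ define an equivariant map $\mu$ from $M_0$ to a vector space. It is injective on $\Bun^d$.

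The map $\mu$ is finite. By homogeneity it suffices to show that $\mu^{-1}(0)$ is the origin. If $\mu=0$, then $B_1,B_2$ are nilpotent and $\mathsf jB_2^kB_1^l\mathsf i=0$ for all $k,l$. By the ADHM relation and induction on the length, $\mathsf j\,b\,\mathsf i=0$ for every word $b$ in $B_1,B_2$. So the closed orbit has $\mathsf i=\mathsf j=0$. Then $B_1,B_2$ commute and are nilpotent, and the orbit is zero.

Next, $\mu$ extends to $\M^{dK}$. We know this for $R_2$. Locally on $\M^{dK}$, a neighbourhood of $z=\infty$ maps to the big cell. Hence the roots of $R_1$ are locally bounded, and $R_1$ extends because $\M^{dK}$ is smooth. For the same reason the Taylor coefficients of $\phi$ at $(\infty,\infty)$ are regular. So $R_3$ extends too.

This extension is proper. Take a family in the dense open part $\Bun^d$ over a punctured disc, with $\mu$ bounded. After a base change it has a limit in $\overline\M^{dK}$, by Lemma \ref{l:stack}. The formula $\phi=1+R_3/(R_1R_2)$ extends the map over the whole disc near $z=\infty$. So the limit has no extra component there, and lies in $\M^{dK}$.

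Thus $\mathcal U^d$ and $\M^{dK}$ are both proper and birational over $\mu(\mathcal U^d)$. Their volumes are equal.
\end{proof}

\subsection{Poles and residues}

Introduce the character
\begin{equation}\label{chi}
\chi_P(a,\ep_1,\ep_2)=\sum_{\alpha\in\Delta}\frac{e^{\alpha(a)+\ep_1+n_\alpha\ep_2}}{(1-e^{\ep_1})(1-e^{\ep_2})}.
\end{equation}
Its formal expansion is $\sum e^{\beta+m\ep_1}$, over real weights $\beta$ and $m\geq1$. We say that a rational function of $a$ \emph{decays} if it tends to zero along a generic ray $a\to\infty$. Here $\ep_1,\ep_2$ are fixed and have irrational ratio.

\begin{prop}\label{p:res}
\begin{enumerate}
\item[(a)] Apart from $\ep_1=0$ and $\ep_2=0$, the poles of $J_\theta$ are simple. They lie on the hyperplanes $\delta=0$, where $\delta=\beta+m\ep_1$, $\beta=\alpha(a)+n\ep_2$ is a real weight, and $m\geq1$.
\item[(b)] At a generic point of such a hyperplane put $a'=a+m\ep_1\alpha^\vee$. Then $\chi_P(a)-\chi_P(a')=1+\sum_le^{Y_l}$ with finitely many nonzero linear forms $Y_l$, and
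\begin{equation}\label{res}
\lim_{\delta\to0}\delta\,J^P(a)=\frac{\bq^{m\beta^\vee}}{\prod_lY_l}\,J^P(a').
\end{equation}
\item[(c)] For $\theta\ne0$ the function $J_\theta$ decays.
\end{enumerate}
\end{prop}

\begin{proof}
The fixed locus of the rotation of $\PP^1_z$ in $\M^\theta$ is $\N^\theta$, attached at $z=0$ to the constant map. The normal directions move and smooth the node. Hence
\begin{equation}\label{Jpsi}
J_\theta=\int_{\N^\theta}\frac1{\ep_1(\ep_1-\psi)},
\end{equation}
where $\psi$ is the cotangent class at $p$.

We localize \eqref{Jpsi} with respect to $T\times\CC^*$, as in \cite{Giv}. If $p$ lies on a contracted component, then $\psi$ is nilpotent and the contribution is a polynomial in $1/\ep_1$. Otherwise $p$ lies on an $m$-fold cover $f$ of the curve of a real weight $\beta$, and $\psi=-\beta/m$. The rest of the curve is then a fixed stable map based at $s_\beta o$. Translation by $s_\beta$ replaces $a$ by $a-\beta\alpha^\vee$. The total contribution for given $(\beta,m)$ is therefore
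\begin{equation}\label{edge}
\frac1{\ep_1(\ep_1+\beta/m)}\cdot\frac1{m\prod_lY_l}\cdot\Bigl[\ep_1J_{\theta-m\beta^\vee}(a-\beta\alpha^\vee)\Bigr]_{\ep_1=-\beta/m}.
\end{equation}
Here $Y_l$ are the nonzero weights of $H^0(f^*TX(-p))$, and $m$ in the denominator is the order of the automorphism group of the cover. The last factor is the integral which contains the smoothing of the node. If $\theta=m\beta^\vee$, it is instead the weight of the infinitesimal automorphism that moves the free end of the cover.

Put $\ep_1=-\beta/m$. The Lefschetz formula, applied on $\PP^1\times\PP^1_w$ to the sheaf in the proof of Lemma \ref{l:stack}, gives
\[
\operatorname{ch}H^0(f^*TX(-p))=\frac{\operatorname{ch}T_{s_\beta o}X-\operatorname{ch}T_oX}{1-e^{-\ep_1}}=\chi_P(a)-\chi_P(a').
\]
The zero weight occurs once in the expansion of $\chi_P(a)$. It does not occur in that of $\chi_P(a')$, because $\alpha(a')+n\ep_2-m\ep_1=0$. Now \eqref{edge} gives (b), and it gives (a) for the poles which involve $\ep_1$.

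By Lemma \ref{l:stack}, $\int_{\N^\theta}\psi^j$ lies in $\ep_2^{-\iota d}\CC[a,\ep_2]$ for every $j$. These integrals are the coefficients of \eqref{Jpsi} at $\ep_1=\infty$. So the only possible pole independent of $\ep_1$ is $\ep_2=0$. This proves (a).

For (c), localize on $\M^\theta$ first with respect to $T$. A fixed component of codimension $j$ contributes $O(|a|^{-j})$. A $T$-fixed map with irreducible source takes values in $X^T$ and is constant. Hence $j\geq1$ when $\theta\ne0$.
\end{proof}

\subsection{The non-stationary Toda equation}

The next equation was proved by Braverman \cite{Br} for the volumes of parabolic Uhlenbeck spaces. We give a proof for the stacks $\M^\theta$.

\begin{prop}\label{p:toda}
With $t=q$ in the potential $V$,
\begin{equation}\label{nstoda}
\Bigl(\ep_1(a,\partial_x)+\ep_1\ep_2\,q\partial_q+\tfrac12\ep_1^2(\partial_x,\partial_x)\Bigr)\Psi=V\Psi.
\end{equation}
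\end{prop}

\begin{proof}
\textbf{Step 1.} We claim that $\int_{\N^\nu}1$ equals $1$ for $|\nu|=1$ and $0$ for $|\nu|>1$. In the first case $\N^\nu$ is a point. In the second case $\dim\N^\nu=2|\nu|-2>\nu_0$, unless $\nu=2\alpha_0^\vee$. So the proper map $R_2$ lowers the dimension, and the integral vanishes. Curves of degree $2\alpha_0^\vee$ through $o$ lie in a fixed $\PP^1$. In this case $\N^\nu$ is compact of positive dimension, and the integral vanishes again.

Let $\mathcal D_\nu$ be the boundary divisor of $\M^\theta$ where a node cuts off a tail of degree $\nu$. It is parametrized by a point of $\M^{\theta-\nu}$, a point of its source different from $p$, and a tail attached there. The first two data form a stack which is proper and birational over $\M^{\theta-\nu}\times\CC_z$. Integrating first over the tail, we get
\begin{equation}\label{Dnu}
\int_{\mathcal D_\nu}1=\begin{cases}J_{\theta-\nu}/\ep_1,&|\nu|=1,\\0,&|\nu|>1.\end{cases}
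\end{equation}

\textbf{Step 2.} Extend the invariant form to $\mathfrak t\oplus\CC K\oplus\CC\mathsf d$ in the usual way, with $(K,\mathsf d)=1$. Put $\hat a=a+\ep_2\mathsf d$. The equivariant line bundles on $X_B$ define a degree two class $\xi$ with values in this space. It has degree $\theta$ on curves of degree $\theta$, and $\xi|_o=\hat a$. Its values at the fixed points lie in the affine Weyl group orbit of $\hat a$. So $(\xi,\xi)=(\hat a,\hat a)$ after localization.

Let $\pi$ be the projection from the universal curve to $\M^\theta$. Let $\zeta$ be the class of the divisor $z=0$ on this curve, and $\mathcal B_\nu$ the class of the divisor of tails of degree $\nu$. Then
\[
f^*\xi=\hat a+\theta\,\zeta-\sum_\nu\nu\,\mathcal B_\nu,
\]
since the two sides have equal degrees on all components of the fibres and agree along the section $p$. We have
\[
\pi_*\zeta=1,\quad \pi_*\zeta^2=\ep_1,\quad \pi_*\mathcal B_\nu=\pi_*(\zeta\mathcal B_\nu)=0,\quad \pi_*(\mathcal B_\nu\mathcal B_{\nu'})=-\delta_{\nu\nu'}\mathcal D_\nu.
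\]
Pushing forward $(\xi,\xi)-(\hat a,\hat a)=0$, we obtain $2(\hat a,\theta)+\ep_1(\theta,\theta)=\sum_\nu(\nu,\nu)\mathcal D_\nu$. Integrate this over $\M^\theta$ and use \eqref{Dnu}:
\[
\Bigl(\ep_1(a,\gamma)+\ep_1\ep_2d+\tfrac12\ep_1^2\gamma^2\Bigr)J_\theta=\sum_{i=0}^rc_iJ_{\theta-\alpha_i^\vee}.
\]
This is \eqref{nstoda}.
\end{proof}

\section{Blow-up relations}\label{s:blow}

In this section $\ep_1,\ep_2$ are real with irrational ratio. This is enough, since our aim is an identity between rational functions.

\subsection{Perturbative factors}

For $b_1,b_2>0$ let $\Gamma_2(X|b_1,b_2)$ be the Barnes double gamma function. Its logarithm is the derivative at $s=0$ of $\sum_{i,j\ge0}(X+ib_1+jb_2)^{-s}$. The function $1/\Gamma_2$ is entire, with zeros at $X=-ib_1-jb_2$. They are simple when $b_1/b_2$ is irrational.

We use the following rule. Suppose that an identity of finite sums with integer coefficients,
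\[
\sum_\nu n_\nu\frac{e^{X_\nu}}{(1-e^{b_{1\nu}})(1-e^{b_{2\nu}})}=\sum_ln'_le^{Y_l},\qquad b_{1\nu},b_{2\nu}>0,
\]
holds under all common rescalings of the exponents. Then, as meromorphic functions of $M$,
\begin{equation}\label{rule}
\prod_\nu\Gamma_2(M+X_\nu|b_{1\nu},b_{2\nu})^{-n_\nu}=\prod_l(M+Y_l)^{n'_l}.
\end{equation}
For large $\operatorname{Re}M$ this follows by the Mellin transform in the scaling parameter, and in general by continuation.

The products which correspond to \eqref{chi} are
\begin{align*}
\Pi_P(a,\ep_1,\ep_2)&=\prod_{\alpha\in\Delta}\Gamma_2(\alpha(a)+\ep_1+n_\alpha\ep_2|\ep_1,\ep_2)^{-1},&&\ep_1,\ep_2>0,\\
\Pi_G(a,\ep_1,\ep_2)&=\prod_{\alpha\in\Delta}\Gamma_2(\alpha(a)+\ep_2|-\ep_1,\ep_2),&&\ep_1<0<\ep_2.
\end{align*}
Define the full partition function
\[
\bJ^P=q^{-a^2/2\ep_1\ep_2}\,e^{(a,x)/\ep_1}\,\Pi_P\,J^P.
\]

All series below are multiples of this exponential prefactor. They have finitely many terms below any given height. Statements about holomorphy refer to their coefficients. Expanding the prefactor in a small displacement of $a$ only introduces polynomials in $x$ and $\log q$.

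For $\alpha\in\Delta$ and $m,n\in\ZZ$ let $H_{\alpha,m,n}$ be the hyperplane $\alpha(a)+m\ep_1+n\ep_2=0$. On it, the shift $a\mapsto a'=a+m\ep_1\alpha^\vee$ multiplies the prefactor by $\bq^{m\beta^\vee}$, where $\beta=\alpha(a)+n\ep_2$. We call a series $F$ \emph{admissible} if it is entire in $a$ and
\begin{equation}\label{adm}
F(a)=F(a+m\ep_1\alpha^\vee)\quad\text{for }a\in H_{\alpha,m,n},\text{ for all }\alpha,m,n.
\end{equation}

\begin{Lemma}\label{l:adm}
\begin{enumerate}
\item[(a)] For $\ep_1,\ep_2>0$ the series $\bJ^G$ and $\bJ^B$ are admissible.
\item[(b)] For $\ep_1<0<\ep_2$ the series $\bJ^G$ is Weyl invariant and has at most simple poles, on the hyperplanes $H_{\alpha,m,n}$. For generic $a\in H_{\alpha,m,n}$ the difference $\bJ^G(a+y\alpha^\vee)-\bJ^G(a'+y\alpha^\vee)$ is regular at $y=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The conditions do not change when $(\alpha,m,n)$ is replaced by $(-\alpha,-m,-n)$. The replacement $m\mapsto-m$ exchanges $a$ and $a'$, and the conditions are empty for $m=0$. If $P=G$ and $n=0$, then $a'=s_\alpha a$. In this case \eqref{adm} follows from Weyl invariance, and in (b) there is no pole. So we may assume that $\beta$ is a real weight and $m\geq1$. Put $\delta=\beta+m\ep_1$.

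(a) The zeros of $\Pi_P$ are simple and are exactly these hyperplanes $\delta=0$. So $\bJ^P$ is entire by Proposition \ref{p:res}(a). Apply \eqref{rule} to $\chi_P(a)-\chi_P(a')=1+\sum e^{Y_l}$ and let $M\to0$. The only vanishing factor of $\Pi_P(a)$ depends on $M+\delta$. Therefore
\[
\lim_{\delta\to0}\Pi_P(a)/\delta=\Pi_P(a')\prod_lY_l.
\]
Multiplying this by \eqref{res} gives \eqref{adm}.

(b) For $n\geq1$, the poles of $Z$ have $m\geq1$ and the poles of $\Pi_G$ have $m\le0$. So all poles of the product are simple. Now the singular factor in \eqref{rule} belongs to $\Pi_G(a')$, and it again depends on $M+\delta$. Therefore
\[
\lim_{\delta\to0}\delta\,\Pi_G(a')=\Pi_G(a)\Big/\prod_lY_l.
\]
By \eqref{res}, the two terms of the difference have equal residues.
\end{proof}

\begin{Lemma}\label{l:uniq}
Let $\ep_1,\ep_2>0$, and let $F=q^{-a^2/2\ep_1\ep_2}e^{(a,x)/\ep_1}\,\Pi_P\sum_\theta F_\theta\bq^\theta$ be admissible. If all $F_\theta$ are rational in $a$ and decay, then $F=0$.
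\end{Lemma}

\begin{proof}
Take $\theta$ of least height with $F_\theta\ne0$. On a zero hyperplane $\beta+m\ep_1=0$ of $\Pi_P$, condition \eqref{adm} reads $(\Pi_PF_\theta)(a)=(\Pi_PF_{\theta-m\beta^\vee})(a')$. The right side vanishes by the choice of $\theta$. Since the zeros of $\Pi_P$ are simple, $F_\theta$ has no poles. It is a decaying polynomial, hence zero.
\end{proof}

\subsection{The blow-up sum}

Let $0<\ep_1<\ep_2$, and let $\Lambda$ be a coset of $Q^\vee$ in the coweight lattice. Put
\begin{gather*}
F(a)=\bJ^P(a,\ep_1,\ep_2-\ep_1|qe^{u\ep_1}),\qquad \bZ(a)=\bJ^G(a,\ep_1-\ep_2,\ep_2|qe^{u\ep_2}),\\
\widehat F(a)=\sum_{k\in\Lambda}F(a+k\ep_1)\,\bZ(a+k\ep_2).
\end{gather*}

We first make this sum explicit. Summing geometric series, we find that
\[
\chi_P(a,\ep_1,\ep_2)-\chi_P(a+k\ep_1,\ep_1,\ep_2-\ep_1)-\chi_G(a+k\ep_2,\ep_1-\ep_2,\ep_2)
\]
is a finite sum of exponentials with signs. For $P=G$ its exponents are the factors of $\ell^G_k:=\ell_k$ in \eqref{ell}. For $P=B$ we must add $\sum_{\alpha>0}e^{\alpha(a)+\ep_1}(1-e^{\alpha(k)\ep_1})/(1-e^{\ep_1})$. The corresponding product is
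\begin{equation}\label{ellB}
\ell_k^B=\ell_k\prod_{\alpha>0}\ep_1^{\alpha(k)}\,\frac{\Gamma(\alpha(a)/\ep_1+\alpha(k)+1)}{\Gamma(\alpha(a)/\ep_1+1)},
\end{equation}
which is a rational function. By \eqref{rule}, $\widehat F=q^{-a^2/2\ep_1\ep_2}e^{(a,x)/\ep_1}\,\Pi_P(a,\ep_1,\ep_2)\,\widehat J$, where
\begin{multline}\label{Jhat}
\widehat J=\sum_{k\in\Lambda}\frac{q^{k^2/2}e^{(k,x)}e^{u\left((a,k)+(\ep_1+\ep_2)k^2/2\right)}}{\ell_k^P}\\
\times J^P(a+k\ep_1,\ep_1,\ep_2-\ep_1|qe^{u\ep_1})\,Z(a+k\ep_2,\ep_1-\ep_2,\ep_2|qe^{u\ep_2}).
\end{multline}
The height of the $k$-th term tends to infinity with $k$. So the sum is well defined and may be rearranged.

\begin{prop}\label{p:blow}
The series $\widehat F$ is admissible for $(\ep_1,\ep_2)$.
\end{prop}

\begin{proof}
The possible poles lie on the hyperplanes $H_{\alpha,m,n}$. Fix a generic point $a$ of one of them. For $k\in\Lambda$ put
\[
p=m+n-\alpha(k),\qquad k^*=k+p\alpha^\vee.
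\]
The map $k\mapsto k^*$ is an involution of $\Lambda$, since it changes the sign of $p$. We have
\[
\alpha(a+k\ep_1)+p\ep_1+n(\ep_2-\ep_1)=0,\qquad \alpha(a+k\ep_2)+m(\ep_1-\ep_2)+p\ep_2=0.
\]
By the first equality and Lemma \ref{l:adm}(a),
\begin{equation}\label{Fsym}
F(a+k^*\ep_1)=F(a+k\ep_1).
\end{equation}
By the second equality, $s_\alpha$ maps $a+k\ep_2+m(\ep_1-\ep_2)\alpha^\vee$ to $a+k^*\ep_2$. Put $\bZ_k(y)=\bZ(a+k\ep_2+y\alpha^\vee)$. Weyl invariance gives
\begin{equation}\label{Zsym}
\bZ\bigl(a+k\ep_2+m(\ep_1-\ep_2)\alpha^\vee+y\alpha^\vee\bigr)=\bZ_{k^*}(-y).
\end{equation}
Hence $E_k(y)=\bZ_k(y)-\bZ_{k^*}(-y)$ is regular at $y=0$, by Lemma \ref{l:adm}(b). This means that the simple poles of $\bZ_k$ and $\bZ_{k^*}$ have opposite residues. By \eqref{Fsym} they cancel in $\widehat F$. So $\widehat F$ is holomorphic outside codimension two, hence entire.

It remains to check \eqref{adm}. In the sum for $\widehat F(a+m\ep_1\alpha^\vee+y\alpha^\vee)$ replace $k$ by $k-m\alpha^\vee$ and use \eqref{Zsym}. We get
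\[
\widehat F(a+y\alpha^\vee)-\widehat F(a+m\ep_1\alpha^\vee+y\alpha^\vee)=\sum_{k\in\Lambda}F(a+k\ep_1+y\alpha^\vee)\,E_k(y).
\]
At $y=0$ the right side vanishes, by \eqref{Fsym} and $E_{k^*}(0)=-E_k(0)$.
\end{proof}

\subsection{Proof of the blow-up relations}

As functions of $a$, the blow-up factors have degrees
\[
\deg\ell_k=\sum_{\alpha>0}\alpha(k)^2=h^\vee k^2,\qquad\deg\ell_k^B=\sum_{\alpha>0}\alpha(k)\bigl(\alpha(k)+1\bigr).
\]

\begin{proof}[Proof of Theorem \ref{thm:2}]
Take $P=G$ and $\Lambda=Q^\vee$, and consider the coefficient of $u^j$ in $\widehat J-Z$ for $j<2h^\vee$. After multiplication by the prefactor and $\Pi_G$ it is admissible, by Proposition \ref{p:blow} and Lemma \ref{l:adm}. The terms with $k\ne0$ decay, because $\deg\ell_k\ge2h^\vee>j$. The constant terms cancel. All remaining terms decay by Proposition \ref{p:res}(c). So this coefficient vanishes by Lemma \ref{l:uniq}.
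\end{proof}

\begin{thm}\label{thm:defect}
Let $\lambda=0$, or $\lambda=\omega_j$ with $m_j=1$. Then
\begin{multline}\label{defect}
\sum_{k\in-\lambda+Q^\vee}\frac{q^{k^2/2}e^{(k,x)}}{\ell_k^B}\,\Psi(a+k\ep_1,\ep_1,\ep_2-\ep_1|q)\,Z(a+k\ep_2,\ep_1-\ep_2,\ep_2|q)\\
=q^{\lambda^2/2}e^{-(\lambda,x)}\,\Psi(a,\ep_1,\ep_2|q).
\end{multline}
\end{thm}

\begin{proof}
Take $P=B$ and $u=0$ in \eqref{Jhat}. The degree of $\ell_k^B$ is positive unless $\alpha(k)\in\{0,-1\}$ for all $\alpha>0$. In the given coset this happens only for $k=-\lambda$, and $\ell^B_{-\lambda}=1$. By Proposition \ref{p:res}(c), all coefficients of the difference of the two sides therefore decay. The result follows from Proposition \ref{p:blow} and Lemmas \ref{l:adm} and \ref{l:uniq}.
\end{proof}

\section{Toda $\tau$ functions}\label{s:tau}

For $\theta=\gamma+dK$ put
\[
\sg(\theta)=(\sg,\gamma)+d,\qquad y^\theta=e^{(\gamma,\eta)}t^{\sg(\theta)},\qquad y_i=y^{\alpha_i^\vee}.
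\]
At first we treat $y_0,\dots,y_r$ as formal variables, with $t\frac d{dt}y^\theta=\sg(\theta)y^\theta$. We call $\sg\in\Omega$ generic if $\sg(\theta)\ne0$ for all $\theta\ne0$.

\subsection{The limit $\ep_1\to0$}\label{ss:limit}

Write $\Psi=\exp(W/\ep_1)$, where $W$ has no constant term. Equation \eqref{nstoda} becomes
\[
(a,\partial_xW)+\ep_2\,q\partial_qW+\tfrac12(\partial_xW)^2+\tfrac12\ep_1(\partial_x,\partial_x)W=V.
\]
It determines the coefficients of $W$ recursively, with denominators $(a,\gamma)+\ep_2d+\frac12\ep_1\gamma^2$. So they are regular at $\ep_1=0$ for generic $a/\ep_2$. From now on $W$ denotes the value at $\ep_1=0$.

Divide \eqref{defect} by $\Psi(a,\ep_1,\ep_2-\ep_1|q)$ and let $\ep_1\to0$. The function $Z$ is regular in this limit by Proposition \ref{p:res}(a). With $q=t$ we obtain
\begin{equation}\label{limit}
\sum_{k\in-\lambda+Q^\vee}\frac{t^{k^2/2}e^{(k,\,x+\partial_aW)}}{\ell_k^B|_{\ep_1=0}}\,Z(a+k\ep_2,-\ep_2,\ep_2|t)=t^{\lambda^2/2}e^{-(\lambda,x)}e^{\partial_{\ep_2}W}.
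\end{equation}

The function $S=(a,x)-\frac{a^2}{2\ep_2}\log t+W$ satisfies the Hamilton--Jacobi equation
\begin{equation}\label{HJ}
\ep_2\,t\partial_tS+\tfrac12(\partial_xS)^2=V.
\end{equation}
Evaluate at $\ep_2=1$ and a generic $a=\sg$, and define $x(t)$ by $\partial_aS=\eta$. This equation reads $x+\partial_aW=\eta+\sg\log t$. It has a unique formal solution
\begin{equation}\label{formal}
x=\eta+\sg\log t+\sum_{\theta>0}x_\theta y^\theta.
\end{equation}

Differentiate \eqref{HJ} in $a$ and compare with the time derivative of $\partial_aS=\eta$. Since $\partial_x\partial_aS$ is invertible, we get $\dot x=\partial_xS$. Differentiating \eqref{HJ} in $x$ now gives $\ddot x=\nabla V$. Differentiating it in $\ep_2$ gives, along the solution,
\[
t\frac d{dt}\,\partial_{\ep_2}S=-t\partial_tS=H.
\]
Thus $e^{\partial_{\ep_2}S}=t^{\sg^2/2}e^{\partial_{\ep_2}W}$ is a $\tau$ function of the formal solution \eqref{formal}.

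From \eqref{ell}, \eqref{ellB} and $\mathsf G(z+1)=\Gamma(z)\mathsf G(z)$ we get, at $(a,\ep_1,\ep_2)=(\sg,0,1)$,
\[
\frac{e^{(k,\eta)}}{\ell_k^B}=s^k\,\frac{C(\sg+k)}{C(\sg)}.
\]
Substitute \eqref{formal} into \eqref{limit} and multiply by $C(\sg)t^{\sg^2/2}$. This proves the following.

\begin{prop}\label{p:formal}
For generic $\sg$, the series \eqref{kyiv} is a $\tau$ function of the formal solution \eqref{formal} of \eqref{toda}. It equals $C(\sg)t^{\sg^2/2}$ times a power series in $y_0,\dots,y_r$ with constant term $1$. If $m_j=1$, the same sum over $-\omega_j+Q^\vee$ equals $t^{\omega_j^2/2}e^{-(\omega_j,x)}\tau$.
\end{prop}

The last expression is the function $\tau_j$ of \eqref{tauj}. Indeed, if $m_j=1$ then $\alpha(\omega_j)\in\{0,1\}$ for all $\alpha>0$, and so $2\rho(\omega_j)=h^\vee\omega_j^2$.

\subsection{Matrix elements}

Let $\mathfrak L$ be the affine Kac--Moody algebra with generators $e_i,f_i,h_i$ and $[h_i,e_j]=A_{ij}e_j$. Its simple roots are $\alpha_0^\vee,\dots,\alpha_r^\vee$. Let $L_j$ be the fundamental module with highest vector $v_j$. We grade it by \emph{depth}, so that $v_j$ has depth $0$ and $f_i$ adds $\alpha_i^\vee$. Let $\la\,,\ra$ be the contravariant bilinear form with $\la v_j,v_j\ra=1$. It is positive definite on the real form of $L_j$ \cite[Theorem 11.7]{Kac}, and $\|\cdot\|$ denotes the associated Hermitian norm.

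Let $D$ act by $\sg(\theta)$ in depth $\theta$. For $\sg\in\Omega$ we have $\sg(\theta)\neq0$ for every root $\theta$ of $\mathfrak L$. So the equation
\begin{equation}\label{gauge}
g^{-1}Dg=D+\sum_{i=0}^rc_if_i
\end{equation}
can be solved, height by height, in the pro-unipotent group generated by the $f_i$. The components $g_\theta$ of the solution are holomorphic on $\Omega$. For generic $\sg$, equation \eqref{gauge} gives
\begin{equation}\label{paths}
g_\theta=\sum_{\alpha_{i_1}^\vee+\dots+\alpha_{i_N}^\vee=\theta}\ \prod_{l=1}^N\frac{c_{i_l}}{\sg(\alpha_{i_1}^\vee+\dots+\alpha_{i_l}^\vee)}\;f_{i_1}\cdots f_{i_N}.
\end{equation}
Define
\[
\T_j=\sum_\theta(-1)^{|\theta|}\,\la g_\theta v_j,g_\theta v_j\ra\,y^\theta.
\]
The next lemma is the standard identity behind the method of \cite{LS}.

\begin{Lemma}\label{l:LS}
We have $\T_j\ddot\T_j-\dot\T_j^2=-c_j^2\,y_j\prod_{i\ne j}\T_i^{-A_{ij}}$ for $0\le j\le r$.
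\end{Lemma}

\begin{proof}
Let $\mathbf Y$ act by $(-1)^{|\theta|}y^\theta$ in depth $\theta$, and put $\{v,v'\}=\la gv,\mathbf Ygv'\ra$. By \eqref{gauge}, $Dgv_j=c_j\,gf_jv_j$. Hence
\[
\T_j=\{v_j,v_j\},\qquad\dot\T_j=c_j\{v_j,f_jv_j\},\qquad\ddot\T_j=c_j^2\{f_jv_j,f_jv_j\}.
\]
Both $g$ and $\mathbf Y$ act factorwise on tensor products. So the left side of the identity equals $\frac12c_j^2\{v,v\}$, where $v=v_j\otimes f_jv_j-f_jv_j\otimes v_j$.

The vector $v$ is singular, has depth $\alpha_j^\vee$, and satisfies $\la v,v\ra=2$. The $h_i$ act on it as they do on $\bigotimes_{i\ne j}v_i^{\otimes(-A_{ij})}$. By complete reducibility these two vectors generate isomorphic modules. Therefore $\{v,v\}=-2y_j\prod_{i\ne j}\T_i^{-A_{ij}}$.
\end{proof}

\begin{Lemma}\label{l:conv}
Locally uniformly in $\sg\in\Omega$, with $N=|\theta|$,
\[
\log\|g_\theta v_j\|\le-\tfrac12N\log N+O(N).
\]
Hence $\T_j$ is an entire function of $y_0,\dots,y_r$.
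\end{Lemma}

\begin{proof}
The square of a weight of $L_j$ does not exceed the square of the highest weight \cite[Proposition 11.4]{Kac}. So a depth $\gamma'+d'K$ of height at most $N$ which occurs in $L_j$ has $\gamma'=O(\sqrt N)$. The eigenvalues of $h_i$ in such depths are then $O(\sqrt N)$. Decomposing with respect to the $i$-th $\mathfrak{sl}_2$, we see that the norm of $f_i$ there is $O(\sqrt N)$ as well.

Consider a term of \eqref{paths} which does not annihilate $v_j$. Its partial sum $\nu_l=\alpha_{i_1}^\vee+\dots+\alpha_{i_l}^\vee$ is a difference of two such depths. So its component in $Q^\vee$ is $O(\sqrt N)$, and $\sg(\nu_l)=l/h^\vee+O(\sqrt N)$. Hence there is $l_0=O(\sqrt N)$ such that $|\sg(\nu_l)|\ge l/2h^\vee$ for $l>l_0$.

For $l\le l_0$ we have $|\sg(\nu_l)|\ge\mu_N(\sg)$. Here $\mu_N$ is the minimum of $1$ and of all $|\sg(\nu)|$ with $\nu>0$, $|\nu|\le l_0$. There are at most $(r+1)^N$ terms in \eqref{paths}. Therefore, for generic $\sg$,
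\begin{equation}\label{est}
\log\|g_\theta v_j\|\le-\tfrac12N\log N+O(N)+O(\sqrt N)\log\bigl(1/\mu_N(\sg)\bigr).
\end{equation}

The minimum $\mu_N$ involves $O(N^{(r+1)/2})$ affine functions of $\sg$. Each is either a positive integer or has gradient bounded away from zero. So in a fixed ball the set $\{\mu_N<\varepsilon\}$ has volume $O(N^{(r+1)/2}\varepsilon^2)$, and the mean of $\log(1/\mu_N)$ over the ball is $O(\log N)$.

The left side of \eqref{est} is plurisubharmonic on $\Omega$. Its value at any point is at most its mean over a small ball centred there. Averaging \eqref{est} over this ball proves the lemma.
\end{proof}

\subsection{Proof of the $\tau$ function conjecture}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $\sg$ be generic, and define $\tilde x$ by
\begin{equation}\label{xT}
(\omega_j,\tilde x)=(\omega_j,\eta+\sg\log t)-\log\bigl(\T_j/\T_0^{m_j}\bigr),\qquad1\le j\le r.
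\end{equation}
Since $\sum_im_iA_{ij}=0$, Lemma \ref{l:LS} can be written as
\[
\Bigl(t\frac d{dt}\Bigr)^2\log\T_0=-te^{-(\vartheta^\vee,\tilde x)},\qquad
\Bigl(t\frac d{dt}\Bigr)^2\log\T_j=-c_j^2e^{(\alpha_j^\vee,\tilde x)}\quad(j\geq1).
\]
It follows that $\tilde x$ satisfies \eqref{toda}. A solution of the form \eqref{formal} is unique, because \eqref{toda} expresses $\sg(\theta)^2x_\theta$ through coefficients of lower height. So $\tilde x=x$.

Along this solution $\dot H=-te^{-(\vartheta^\vee,x)}$. By Proposition \ref{p:formal}, the series $\log\T_0$ and $\log\bigl(\tau/C(\sg)t^{\sg^2/2}\bigr)$ have the same second derivative. Neither has a constant term, so they coincide. With \eqref{tauj} and \eqref{xT}, and with $\omega_0=0$, we get
\begin{equation}\label{final}
\tau_j=t^{\rho(\omega_j)/h^\vee-(\omega_j,\sg)}\,e^{-(\omega_j,\eta)}\,\bigl(C(\sg)t^{\sg^2/2}\bigr)^{m_j}\,\T_j,\qquad0\le j\le r.
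\end{equation}

For $m_j=1$ the left side is the series of Proposition \ref{p:formal}. Its terms, indexed by $k$ and the instanton number, correspond to distinct monomials $y^\theta$. So \eqref{final} holds term by term. These terms are holomorphic on $\Omega$ by Proposition \ref{p:res}(a), and so are the coefficients of $\T_j$. Hence the identity extends to all $\sg\in\Omega$. For the other $j$ we take \eqref{final} as the definition of $\tau_j$.

Now (a) follows from Lemma \ref{l:conv}, and (b) from Lemmas \ref{l:LS} and \ref{l:conv}.

Under the assumption of (c), all $\operatorname{Re}\sg(\alpha_i^\vee)$ are positive. So all $y_i$ tend to $0$ as $t\to+0$. Formula \eqref{xT} then defines a genuine solution of \eqref{toda} with the required asymptotics. The relation $\dot\tau/\tau=H$ is an identity of convergent power series in the $y_i$. It holds for generic $\sg$ by Proposition \ref{p:formal}, and for the remaining $\sg$ by continuity.
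\end{proof}

\begin{Remark}
The term $k=0$ of \eqref{final} gives a formula for the self-dual Nekrasov function of any group:
\[
Z_d(\sg,-1,1)=(-1)^{h^\vee d}\,\la g_{dK}v_0,g_{dK}v_0\ra.
\]
For example, let $G=Sp_4$, with long roots $\pm2\sg_1,\pm2\sg_2$. Then $h^\vee=3$, $g_Kv_0=f_2f_1f_0v_0/(2\sg_1\sg_2)$ and $\|f_2f_1f_0v_0\|^2=2$. So $Z_1=-1/(2\sg_1^2\sg_2^2)$. This is indeed the volume of $\mathcal U^1=\CC^2\times(\CC^4/{\pm1})$.
\end{Remark}

\section{Concluding remarks}\label{s:end}

\begin{itemize}
\item For simply laced $G$, the function $Z$ is, up to normalization, the norm of the Whittaker vector of the $W$-algebra of $G$ \cite{BFN}. The condition $\ep_1+\ep_2=0$ corresponds to central charge $c=r$. In this case \eqref{kyiv} is an expansion in irregular $W$-algebra conformal blocks.

\item If $\sg(\alpha_i^\vee)=1/h^\vee$ for all $i$, then $g=\exp(h^\vee\sum c_if_i)$. Formula \eqref{final} then writes the Fourier series of Nekrasov functions as a matrix element between two such exponentials applied to $v_0$. Up to normalization, this is the formula that Nekrasov and Okounkov proved for $SU(N)$ and conjectured for other groups \cite[\S5.4]{NO}.

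\item As in \cite{BS}, we do not describe the solutions with $\sg\notin\Omega$, where the terms of \eqref{kyiv} have poles. We also treat only the pure gauge theory, so there is no analogue here of the Painlev\'e VI theorem of \cite{BS}. It would be interesting to extend Proposition \ref{p:blow} to theories with matter, and to the $K$-theoretic partition functions which appear in \cite{BGM}.
\end{itemize}

\end{document}
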